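\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{ques}[prop]{Question}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[prop]{Definition}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\CP{{\mathbb C \mathbb P}}
\def\Int{\mathop{\rm int}\nolimits}
\def\cl{\mathop{\rm cl}\nolimits}
\def\tw{\mathop{\rm tw}\nolimits}
\def\tb{\mathop{\rm tb}\nolimits}
\def\rot{\mathop{\rm rot}\nolimits}
\def\SW{\mathop{\rm SW}\nolimits}
\def\co{\colon\thinspace}

\begin{document}
\title{Every open 4--manifold has uncountably many smoothings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connected, noncompact topological 4--manifold without boundary, orientable or not, has continuum many diffeomorphism types of smoothings in each stable isotopy class. These can be indexed by the sets of positive integers so that one embeds smoothly in another exactly when the corresponding sets are nested. The main step is to find, on an arbitrary open 4--manifold, a smoothing for which every compact subset of the orientation double cover embeds in a closed symplectic 4--manifold. This uses a symplectic substitute for a 3--handle. We then modify the smoothing by torus surgeries, and distinguish the results by the primes that they force to divide Seiberg--Witten invariants.
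\end{abstract}
\maketitle

\section{Introduction}

By an {\em open 4--manifold} we mean a connected, noncompact, second countable topological 4--manifold without boundary. Quinn \cite{Q} proved that all of these can be smoothed. The simplest one, $\R^4$, has uncountably many diffeomorphism types of smoothings by a theorem of Taubes \cite{Taubes}. An exotic $\R^4$ can be end-summed onto any open 4--manifold, so one expects the same abundance in general. The difficulty is that a manifold with complicated ends might absorb the summand. The resulting problem dates from the 1980s, and is Question~1.1 of Gompf's paper \cite{MinGen}.

\begin{ques}\label{Q}
Must an open 4--manifold have uncountably many smoothings up to diffeomorphism? Must it have infinitely many, or even two?
\end{ques}

Part of the classification of smoothings is homotopy theoretic. Two smoothings of $X$ are {\em stably isotopic} if they induce isotopic smoothings of $X\times\R$. The stable isotopy classes on an open 4--manifold correspond to the elements of ${\rm H}^3(X;\Z_2)$, and each is realized on $X$ itself \cite{KS}, \cite{Q}, \cite{FQ}. Thus, the strongest form of Question~\ref{Q} asks for uncountably many diffeomorphism types in every such class.

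The known answers all restrict the topology of $X$. Gauge theory on periodic ends gives uncountable families when an end of $X$ is suitably related to a definite manifold; see \cite{DF}, \cite{menag}, \cite{Fa} and \cite[Section~9.4]{GS}. Bi\v zaca and Etnyre \cite{BE} obtained countably infinite families on manifolds with collared ends, and Taylor \cite{T} did so under finiteness conditions on 2--homology and 3--handles. Gompf \cite{MinGen} brought in the adjunction inequality for Stein surfaces. His Theorem~1.2 states that the interior $X$ of a handlebody with indices at most 2 always has an exotic smoothing, has infinitely many unless it is aspherical with ${\rm H}_2(X)=0$, and has uncountably many when ${\rm H}_2(X)$ has infinite rank. He also treats certain ends described by nests of 2--handlebodies. Bennett \cite{B} combined this method with Taylor's by finding large exotic $\R^4$'s in Stein surfaces. Recently Eli, Hom and Lidman \cite{EHL} used end Floer homology to obtain new countable families on $M\times\R$ for every closed 3--manifold $M$, and they record the uncountable case of Question~\ref{Q} as open. For general $X$, not even a second smoothing was known. In fact, \cite[Section~8]{MinGen} raises the possibility of a manifold on which every smoothing absorbs the universal $\R^4$ of Freedman and Taylor \cite{FT}, leaving just one smoothing in each stable class.

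We answer the question in its strongest form.

\begin{thm}\label{main}
Every open 4--manifold has $2^{\aleph_0}$ diffeomorphism types of smoothings in each stable isotopy class.
\end{thm}

\noindent There cannot be more, since smooth manifolds are determined in this dimension by their countable triangulations. The smoothings are already distinguished by their compact subsets:

\begin{thm}\label{order}
Each stable isotopy class on an open 4--manifold $X$ contains smoothings $X_S$, indexed by the subsets $S\subset\Z^+$, with the following properties.
\begin{itemize}
\item[a)] If $S\subset S'$, then $X_S$ embeds smoothly in $X_{S'}$.
\item[b)] If $S\not\subset S'$, then some compact subset of $X_S$ has no neighborhood that embeds smoothly in $X_{S'}$.
\end{itemize}
\end{thm}

\noindent The embeddings excluded in (b) need not be proper or respect orientations. For $X=\R^4$, the theorem shows that the partially ordered set of compact equivalence classes contains the power set of $\Z^+$. This may be compared with the two-parameter families of \cite{infR4} and \cite{menag}.

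To prevent absorption, we start from a smoothing that is visible to gauge theory. In \cite{MinGen} this role is played by Stein structures, which require the absence of 3--handles. The following replacement is always available.

\begin{thm}\label{introtight}
Each stable isotopy class on an open 4--manifold contains a smoothing for which every compact subset of the orientation double cover has a neighborhood that embeds smoothly, preserving orientation, in a closed symplectic 4--manifold.
\end{thm}

Section~\ref{Background} states the results that we use from the literature. In Section~\ref{Handles}, we show that a convex surface with vanishing Euler class in the boundary of a Liouville domain can be killed symplectically, by attaching the product of an interval with a suitable 3--manifold. One 3--manifold can be made to work for two unrelated contact structures, which is what the nonorientable case requires. The symplectic form is that of Eliashberg and Thurston \cite{ET} on a thickened foliated 3--manifold. Symplectic cobordisms containing 3--handles were constructed earlier in special situations by Gay \cite{Gay} and Wendl \cite{We}, and topological embeddings of 3--manifolds in symplectic 4--manifolds were studied by Mukherjee \cite{Mu}. Section~\ref{Tight} proves a relative version of Theorem~\ref{introtight}. Its final step, taking common refinements of Casson handles adapted to the two orientations, comes from \cite{Ann} and \cite{MinGen}. In Section~\ref{Uncountable}, we associate to each prime $p$ an exotic $\R^4$ that forces Seiberg--Witten invariants to be divisible by $p$, and deduce Theorem~\ref{order}. Here we use surgery on nullhomologous tori in the manner of Fintushel, Park and Stern \cite{FPS}. The idea of making a handle Stein by a modification that preserves the ambient homeomorphism type goes back to Akbulut and Matveyev \cite{AM}, who used corks. Unlike the smoothings of \cite{MinGen}, ours do not come with Stein structures or prescribed genus functions.

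\section{Preliminaries}\label{Background}

All handle decompositions will be locally finite. We write $\widetilde X$ for the orientation double cover of $X$, with its tautological orientation. When $X$ is orientable, this consists of two oppositely oriented copies of $X$. Two smoothings of an open 4--manifold $X$ have a difference class in ${\rm H}^3(X;\Z_2)$, which vanishes exactly when they are stably isotopic. It is natural under restriction to open subsets, and lifts to ${\rm H}^3(X,U;\Z_2)$ if the smoothings agree on an open set $U$ \cite{KS}, \cite[Chapter~8]{FQ}.

Plane fields will be cooriented. A {\em convex domain} is a compact symplectic 4--manifold $(W,\omega)$ without closed components, together with a positive contact structure $\xi$ on $\partial W$ such that $\omega|\xi>0$. This is a weak filling, except that neither $W$ nor $\partial W$ need be connected. It is a {\em Liouville domain} if $\omega$ has a primitive whose dual vector field points out along $\partial W$ and whose restriction there defines $\xi$. By adding a piece of the symplectization to a Liouville domain, we can arrange this restriction to be a large constant multiple of any preassigned contact form for $\xi$. A {\em positive confoliation} on an oriented 3--manifold is the kernel of a nowhere zero 1--form $\eta$ with $\eta\wedge d\eta\ge0$.

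\begin{thm}\label{facts}
\begin{itemize}
\item[a)] {\rm \cite{E}, \cite{W}, \cite{EH}} Attaching a 1--handle to a convex domain, or a 2--handle along a Legendrian knot with framing one less than the contact framing, gives a convex domain. The new contact structure depends only on the old one and the attaching data, and agrees with the old one away from the handle. Liouville domains remain Liouville.
\item[b)] {\rm \cite[Theorem~2.4.1]{ET}} A smooth positive confoliation on a closed, connected 3--manifold, other than the foliation of $S^2\times S^1$ by spheres, is a $C^0$--limit of positive contact structures.
\item[c)] {\rm \cite{Ecap}, \cite{Et}} Every convex domain embeds symplectically in a closed, connected symplectic 4--manifold.
\end{itemize}
\end{thm}

\noindent For (c), one can first use 1--handles to make the domain and its boundary connected. The handles in (a) are called {\em Weinstein handles}, and a {\em Weinstein domain} is one built with them from standard 4--balls. If the determinant line bundle is trivialized before a Weinstein 2--handle is attached, the obstruction to extending the trivialization over the handle is the rotation number of the attaching circle \cite[Proposition~2.3]{Ann}.

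We will attach thickened surfaces as well as thickened disks. For a Legendrian knot $L$ with a given smooth framing, let $\tw(L)$ be the contact framing minus the given one.

\begin{lem}\label{surface}
Let $W$ be a Liouville domain whose determinant line bundle is trivialized.
\begin{itemize}
\item[a)] Let $D$ be a sphere with $n+1$ holes, and attach $D\times D^2$ along an oriented, framed Legendrian link $L_0\cup\dots\cup L_n$ in $\partial W$. Suppose that $s=\sum\tw(L_i)+n-1\ge0$. Then the attachment is realized by Weinstein 1--handles and a single Weinstein 2--handle. The rotation number of the latter can be taken to be $\sum\rot(L_i)+j$ for any $j\in\{-s,-s+2,\dots,s\}$.
\item[b)] Let $L\subset\partial W$ be an oriented, framed Legendrian knot, and let $r\equiv\tw(L)+\rot(L)+1$ mod~2. If $F$ is an oriented surface with one boundary component and sufficiently large genus, then attaching $F\times D^2$ along $L$ is realized by Weinstein handles, including just one of index 2, with rotation number $r$.
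\end{itemize}
\end{lem}

\begin{proof}
Cutting $D$ along $n$ arcs exhibits $D\times D^2$ as $n$ 1--handles, joining $L_0$ to the other $L_i$, and a 2--handle along the connected sum of the $L_i$ through these 1--handles. Its framing is the sum of the given framings. Each Legendrian connected sum adds rotation numbers, and adds contact framings with an extra $+1$ \cite{EHsum}. The attaching circle therefore has $\tw=s+1$. Stabilizing it $s$ times, with any choice of signs, proves (a).

For (b), let $T_0$ be a punctured torus, so that $T_0\times D^2$ is a 4--ball with two 1--handles. The knot $\partial T_0\times\{0\}$ with its product framing has a Legendrian representative with $\tw=1$ and $\rot=0$, namely the attaching circle in the usual Stein diagram of $T^2\times D^2$ \cite{Ann}. Apply (a) to $L$ and $g$ copies of this knot, in the disjoint union of $W$ with $g$ copies of $T_0\times D^2$. This attaches a surface of genus $g$, with $s=\tw(L)+2g-1$.
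\end{proof}

We refer to \cite[Section~2]{MinGen} for Casson handles. Each is homeomorphic to an open 2--handle relative to its attaching region \cite{F}. Any two Casson handles attached along the same framed circle have a common refinement, which embeds smoothly in both relative to the attaching region. A kinky handle with enough positive double points can be attached along any framed knot by Weinstein handles \cite[proof of Theorem~3.1]{Ann}. Repeating this at each stage gives the following.

\begin{lem}\label{casson}
For a framed link in a closed contact 3--manifold $M$, there are Casson handles along its components with the following property. If $M$ is a union of boundary components of a convex domain, then attaching the first $n$ stages of these Casson handles gives a convex domain, for every $n$. \qed
\end{lem}

Finally, let $Z$ be a smooth, closed, connected, oriented 4--manifold with $b^+(Z)>1$. We use the integer Seiberg--Witten invariants of spin$^c$ structures on $Z$, taken to be zero unless the expected dimension is zero. Let $\delta(Z)\ge0$ be the greatest common divisor of all of them.

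\begin{thm}\label{sw}
\begin{itemize}
\item[a)] {\rm \cite{TaubesSW}} If $Z$ is symplectic, its canonical spin$^c$ structure has invariant $\pm1$. In particular, $\delta(Z)=1$.
\item[b)] {\rm \cite{FS}} If $Z$ contains a smoothly embedded sphere of square 0 whose homology class has infinite order, then $\delta(Z)=0$.
\item[c)] {\rm \cite{MMS}} Let $E$ be compact, connected and oriented, with $\partial E=T^3$ and $b^+(E)>1$. Let $\mathfrak s$ be a spin$^c$ structure on $E$ whose Chern class vanishes on $\partial E$. For primitive $\gamma\in{\rm H}_1(T^3)$, glue $T^2\times D^2$ to $E$ so that $\gamma$ bounds a disk, and let $\SW(\gamma,\mathfrak s)$ be the sum of the invariants of all extensions of $\mathfrak s$. With suitable sign conventions, $\SW(\gamma,\mathfrak s)$ is a linear function of $\gamma$.
\end{itemize}
\end{thm}

\section{A symplectic substitute for 3--handles}\label{Handles}

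Let $\Sigma$ be a closed, connected, orientable surface in a contact 3--manifold. By Giroux \cite{Gi}, after a small isotopy $\Sigma$ is {\em convex}, so it has an arbitrarily small neighborhood $\Sigma\times\R$ on which the contact structure $\xi$ is defined by an $\R$--invariant form
$$\lambda=\lambda_0+u\,dt.$$
Here $\lambda_0$ is a 1--form and $u$ is a function on $\Sigma$. The zero set of $u$ is nonempty and cut out transversely, and
$$\langle e(\xi),\Sigma\rangle=\pm\bigl(\chi\{u\ge0\}-\chi\{u\le0\}\bigr).$$
We wish to attach $N\times[-\tau,\tau]$ along $\Sigma\times[-\tau,\tau]$, where $\partial N=\Sigma$. The symplectization has the form $d(e^r\lambda)=d(e^r\lambda_0)-dt\wedge d(e^ru)$, which suggests the structure that $N$ should carry.

\begin{de}\label{spans}
A compact, connected 3--manifold $N$ with $\partial N=\Sigma$ {\em spans} $\lambda$ if it has a closed 2--form $\beta$ and 1--forms $\alpha,\eta_+,\eta_-$ such that
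\begin{itemize}
\item[i)] $\alpha\wedge\beta$ is a volume form, which we use to orient $N$,
\item[ii)] $\pm\eta_\pm\wedge d\eta_\pm\ge0$ and $\pm\eta_\pm\wedge\beta>0$, and
\item[iii)] on a collar $\Sigma\times[0,\epsilon)$ with second coordinate $r$, and for some constant $h>0$,
$$\alpha=-d(e^ru),\qquad\beta=d(e^r\lambda_0),\qquad\eta_\pm=e^r\lambda_0\pm h\alpha.$$
\end{itemize}
\end{de}

\begin{lem}\label{glue}
If $N$ spans $\lambda$, there are constants $t_0>\tau>0$ with the following property. Suppose that the boundary of a Liouville domain $W$ contains $\Sigma\times[-t_0,t_0]$, with contact form a positive constant multiple of $\lambda$ there. Then attaching $N\times[-\tau,\tau]$ along $\Sigma\times[-\tau,\tau]$ gives a convex domain. Finitely many such attachments can be made at once in disjoint regions. The contact structure on each resulting boundary component can be chosen to depend only on the adjacent attached pieces and on the contact form, up to a constant factor, on the part of $\partial W$ that it contains.
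\end{lem}

\begin{proof}
Rescaling the form on the attached piece, we may take the constant multiple to be 1. Let $\omega=\beta+d(t\alpha)$ on $N\times[-\tau,\tau]$. Then
$$\omega\wedge\omega=2\,dt\wedge\alpha\wedge(\beta+t\,d\alpha),$$
so $\omega$ is symplectic for small $\tau$. The face $N\times\{\pm\tau\}$ has boundary orientation $\pm N$. By (ii), $\eta_\pm$ defines a positive confoliation on that face, on which $\omega$ is positive when $\tau$ is small. By (iii), $\omega=d(e^r\lambda)$ near $\Sigma\times[-\tau,\tau]$. The same formula holds with $r\le0$ on a collar in $W$. Thus the forms fit together, and near the attaching region the union is modeled on the subset $\{r\le0\}\cup\{|t|\le\tau\}$ of the symplectization.

Round the two corners $(r,t)=(0,\pm\tau)$ by slightly enlarging this region of the $(r,t)$--plane. The vector field $\partial_r\pm h\partial_t$ is $\omega$--dual to the primitive $e^r\lambda\pm h\alpha$ of $\omega$. It points out of both faces at the corresponding corner, hence out of the rounded hypersurface. This primitive therefore restricts to a positive contact form there, and $\omega$ is positive on its kernel. On the face $t=\pm\tau$ it is $\eta_\pm$, and on the face $r=0$ it is $\lambda\mp h\,du$.

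To return to $\lambda$ along $r=0$, use $\eta=\lambda-H(t)\,du$, where $H$ changes from $\pm h$ to 0 as $|t|$ increases. Since $du\wedge d\lambda=0$, we have
$$\eta\wedge d\lambda=\lambda\wedge d\lambda,\qquad
\eta\wedge d\eta=\lambda\wedge d\lambda+H'(t)\,\lambda_0\wedge du\wedge dt.$$
Both are positive when $|H'|$ is small, which can be arranged with $H=0$ near $\pm t_0$ if $t_0$ is large. The whole new boundary now has a smooth positive confoliation on which $\omega$ is positive. It is contact somewhere on each component, so Theorem~\ref{facts}(b) supplies the contact structure. The last sentence of the lemma holds because the stated data determine both the confoliation and, up to scale, the restriction of $\omega$ to that component.
\end{proof}

The main lemma of this section produces spanning manifolds. Its two contact structures may induce either orientation on $\Sigma\times\R$, and need not be related to each other.

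\begin{lem}\label{exist}
Let $\xi_1$ and $\xi_2$ be $\R$--invariant contact structures on $\Sigma\times\R$ whose Euler classes vanish on $\Sigma$. Then they have invariant contact forms $\lambda_1$ and $\lambda_2$ that are spanned by the same 3--manifold $N$.
\end{lem}

We first construct the forms $\alpha$, on a manifold with some extra boundary tori.

\begin{lem}\label{cover}
For $i=1,2$, let $u_i\co\Sigma\to\R$ have a nonempty, transversely cut out zero set, with $\chi\{u_i\ge0\}=\chi\{u_i\le0\}$. After we change $u_1$ by an isotopy of $\Sigma$ and multiply each $u_i$ by a positive function, there is a compact, connected, orientable 3--manifold $N^\circ$, bounded by $\Sigma$ and some tori, with nowhere zero closed 1--forms $\alpha_1,\alpha_2$ such that
\begin{itemize}
\item[a)] $\alpha_i=-d(e^ru_i)$ on a collar of $\Sigma$,
\item[b)] each of the tori is the level $\rho=1$ of a collar with coordinates $(s,\varphi,\rho)\in(\R/\Z)^2\times[0,1]$, in which $\alpha_i=a_i\,ds+b_i\,d\varphi$ for constants $a_i\ne0$ and $b_i$, and
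\item[c)] for each $i$, every point of $N^\circ-\Sigma$ is joined to one of the tori by a path in $N^\circ-\Sigma$ lying in a leaf of $\ker\alpha_i$.
\end{itemize}
\end{lem}

\begin{proof}
Let $B\subset\R^3$ be the unit ball, and put $f_1=x+y$ and $f_2=x-y$. We will express $\Sigma$ as a branched cover of $\partial B$ so that $u_i$ is the pullback of $f_i$, and extend the cover over the complement of $B$ in a thickened torus.

Let $\Gamma_i=u_i^{-1}(0)$. Isotope $\Gamma_1$ so that it crosses $\Gamma_2$ transversely in at least four points, with each component of either meeting the other. If a region of $\Sigma$ cut along $\Gamma_1\cup\Gamma_2$ is not a disk, it contains a nonseparating arc from an edge in $\Gamma_1$ to an edge in $\Gamma_2$. Push a finger of $\Gamma_1$ along this arc and across $\Gamma_2$. This lowers the first Betti number of that region, creates a bigon, and preserves the topological types of the other regions. Thus, we may assume all regions are disks.

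The circles $f_i=0$ meet at the poles of $\partial B$, and divide it into four lunes indexed by the signs of $(f_1,f_2)$. Orient $\Sigma$. The sign of $du_1\wedge du_2$ alternates at consecutive crossings along either $\Gamma_i$, and $df_1\wedge df_2$ has opposite signs at the two poles. Send each crossing to the pole with the same sign, and each edge to the appropriate meridian. This extends to an orientation-preserving local diffeomorphism near $\Gamma_1\cup\Gamma_2$, under which the sign of $u_i$ is that of $f_i$. The boundary of a region with $2m$ corners then covers the boundary of a lune $m$ times, so the map extends over the region with $m-1$ simple branch points. We obtain a smooth, simple branched covering $p\co\Sigma\to\partial B$ of some degree $d\ge2$. After multiplying by positive functions, $u_i=f_i\circ p$.

Let $n_{\pm\pm}$ count the branch points over the four lunes. By the Riemann--Hurwitz formula, our two hypotheses on Euler characteristics say that
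$$n_{++}+n_{+-}=n_{-+}+n_{--},\qquad n_{++}+n_{-+}=n_{+-}+n_{--}.$$
Hence $n_{++}=n_{--}$ and $n_{+-}=n_{-+}$. We may take the branch values to be distinct points of the equator, close to the centers $(\pm1,0,0)$ and $(0,\pm1,0)$ of the lunes. Draw a strand from each branch value to the boundary of a large rectangle in the $(x,y)$--plane, initially radial and then parallel to the nearby axis. Opposite sides of the rectangle receive equally many strands. We call a strand {\em horizontal} if $|dy|<|dx|$ along it, and {\em vertical} if $|dx|<|dy|$. Both $df_i$ are nonzero along strands of either kind.

Trivializing $p$ over the northern hemisphere labels each strand by a transposition in the symmetric group $\mathfrak S_d$. The product of the labels around $B$ is 1. We now add horizontal strands running all the way across the rectangle, between $B$ and its top side, with labels satisfying the Wirtinger relations at crossings. Such a labeled diagram determines a branched cover of (rectangle)$\times[-2,2]-\Int B$ that extends $p$ and is trivialized over $z=2$. Our goal is to make the sequences of labels on opposite sides agree.

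A new strand may pass over one vertical strand and under the rest, with any desired label at the overcrossing. It conjugates the label of that vertical strand by the chosen transposition, without affecting the others. Since all transpositions are conjugate, finitely many such strands make the sequence on the top side equal to that on the bottom. Next add strands passing under all of the vertical ones. Choose their labels on the left side so that they generate $\mathfrak S_d$, and so that the product of the entire left sequence is 1. These last labels arrive on the right conjugated by a single permutation, so the right sequence also generates $\mathfrak S_d$. Its product is 1, because the product around the rectangle is 1 and the top and bottom agree. By the classical theorem of L\"uroth, Clebsch and Hurwitz (see \cite{BeEd}), the braid group acts transitively on sequences of transpositions of a given length that generate $\mathfrak S_d$ and have product 1. Thus, appending a braid on the right makes the left and right sequences equal. We lengthen the rectangle enough that the strands of this braid are horizontal.

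Now identify opposite sides of the rectangle. The result is a branched covering
$$N^\circ\to T^2\times[-2,2]-\Int B$$
extending $p$, and radially a product near $\partial B$. Its domain is connected since $\Sigma$ is. Let $\alpha_i$ be the pullback of $-df_i$. This is nowhere zero, since $df_i$ is nonzero along the branch curves. Taking $e^r$ to be the distance from the origin gives (a). The remaining boundary components are unbranched covers of $T^2\times\{\pm2\}$. Linear coordinates on them for which $\partial_s$ lifts a multiple of $\partial_x$ give (b). For (c), move parallel to the $z$--axis, away from the plane $z=0$, and lift this path.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{exist}]
Apply Lemma~\ref{cover} to the coefficients $u_i$ of $dt$ in invariant contact forms for $\xi_i$. The isotopy is harmless, since it extends over any manifold bounded by $\Sigma$. We rescale the contact forms along with the functions $u_i$ to obtain $\lambda_1$ and $\lambda_2$.

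Let $c_0$ exceed all of the numbers $|b_i/a_i|$, for both $i$ and all boundary tori. For sufficiently large $g$, every translation of $\R$ by at most $c_0$ is a product of $g$ commutators in the universal cover of $PSL(2,\R)$, acting on the universal cover of $\R/\Z$ \cite{Wood}. Let $G$ be a surface of such a genus $g$, with one boundary component. Then for each $|c|\le c_0$ there is a smooth foliation of $G\times S^1$, transverse to the circles, that equals $\ker(ds+c\,d\varphi)$ near the boundary. Here $\varphi$ and $s$ are the coordinates on $\partial G$ and $S^1$. Form $N$ by gluing a copy of $G\times S^1$ to each of the extra tori of $\partial N^\circ$, using the coordinates in (b).

Fix $i$ and drop it from the notation, writing $\lambda=\lambda_0+u\,dt$. Since $d(e^r\lambda)$ is symplectic, $\alpha\wedge d(e^r\lambda_0)$ is a volume form near $\Sigma$. Orient $N$ accordingly. Reversing $\varphi$ where necessary, we may assume $\alpha\wedge d\rho\wedge d\varphi>0$ on each collar in (b).

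We claim that $e^r\lambda_0$ extends from a neighborhood of $\Sigma$ to a form $\theta$ on $N^\circ$ with $\alpha\wedge d\theta>0$. Given $q\in N^\circ-\Sigma$, use (c) to find an embedded arc in a leaf that starts just before $q$, avoids $\Sigma$, and ends transversely on a boundary torus. Near the arc choose positive coordinates $(x_1,x_2,x_3)$, with the arc on the $x_1$--axis, the torus at the maximum of $x_1$, and $\alpha=dx_3$. Let
$$\sigma_q=k(x_1)\,l(x_2,x_3)\,dx_2,$$
where $l\ge0$ is a bump function at the origin, and $k$ is nondecreasing, vanishes near the initial end of the arc, and has positive derivative at $q$. This form extends by zero over $N^\circ$. It satisfies $\alpha\wedge d\sigma_q\ge0$, with strict inequality at $q$. Now take any extension of $e^r\lambda_0$. The set where the desired inequality fails is compact and disjoint from $\Sigma$, so adding large multiples of finitely many $\sigma_q$ proves the claim.

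Next we normalize $\theta$ near the tori. Let $\psi(\rho)$ be a smooth function vanishing for $\rho\le0$, with $\psi'>0$ on $(0,1]$. Cut off $\theta$ over $\frac13\le\rho\le\frac23$ and add $\psi(\rho)\,d\varphi$. If $\psi$ is first multiplied by a large constant, the inequality $\alpha\wedge d\theta>0$ persists. Thus, we may assume $\theta=\psi(\rho)\,d\varphi$ near $\rho=1$. Put $\beta=d\theta$ on $N^\circ$, and extend it over each $G\times S^1$ as the pullback of an area form on $G$. Extend $\alpha$ as the sum of $a\,ds$ and a 1--form from $G$, keeping the formula in (b) on a collar $1\le\rho\le2$. Then $\beta$ is closed and $\alpha\wedge\beta>0$ on $N$.

On $N^\circ$, let $\eta_\pm=\theta\pm h\alpha$. There,
$$\eta_\pm\wedge d\eta_\pm=\eta_\pm\wedge\beta=\theta\wedge\beta\pm h\,\alpha\wedge\beta,$$
so Definition~\ref{spans}(ii) holds for all large $h$. Extend $\psi$ to a nondecreasing function that is constant near $\rho=2$, and use $\eta_\pm=\psi\,d\varphi\pm h\alpha$ for $1\le\rho\le2$. On these collars,
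$$\eta_\pm\wedge d\eta_\pm=\pm h\psi'\,\alpha\wedge d\rho\wedge d\varphi,\qquad \eta_\pm\wedge\beta=\pm h\,\alpha\wedge\beta,$$
so (ii) still holds. Near $\rho=2$ we have $\eta_\pm=\pm ha\,(ds+c_\pm\,d\varphi)$, where $c_\pm=b/a\pm\psi(2)/(ha)$. For large $h$, we have $|c_\pm|\le c_0$. We can then extend $\eta_\pm$ over the rest of $G\times S^1$ so that it defines a foliation and takes the value $\pm ha$ on $\partial_s$. There $\eta_\pm\wedge d\eta_\pm=0$ and $\eta_\pm\wedge\beta=\pm h\,\alpha\wedge\beta$. Hence $N$ spans $\lambda$.
\end{proof}

\section{Tight smoothings}\label{Tight}

\begin{de}
A smoothing of an open 4--manifold $X$ is {\em tight} if every compact subset of $\widetilde X$ has a neighborhood that embeds smoothly, preserving orientation, in a convex domain.
\end{de}

\noindent By Theorem~\ref{facts}(c), the case $P=\emptyset$ of the next theorem implies Theorem~\ref{introtight}.

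\begin{thm}\label{tight}
Let $X$ be a smooth, open 4--manifold, and let $P\subset X$ be a locally finite disjoint union of compact, connected, codimension--0 submanifolds. Suppose that each component of $P$ lies in a contractible open subset of $X$, has torsion-free ${\rm H}_1$, and for each of its two orientations admits the structure of a Weinstein domain with $c_1=0$. Then $X$ has a tight smoothing that is stably isotopic to the given one and agrees with it near $P$.
\end{thm}

The proof replaces the 2--handles of $X$ by thickened surfaces and its 3--handles by thickened 3--manifolds, and omits the 4--handles. This gives a manifold $Y$ whose orientation cover is exhausted by convex domains. We will embed $X$ in a manifold made from $Y$ by adding only 1-- and 2--handles, and turn the latter into Casson handles.

\begin{proof}
After enlarging $P$ by a collar, we need only preserve the smoothing on its interior. Choose a locally finite cover of $X-\Int P$ by contractible, relatively open sets with compact closure. Call a set {\em small} if it lies in one of these. A sufficiently fine triangulation gives a handle decomposition of $X$ relative to $P$, with indices from 0 to 4, such that the union of each handle with all of the handles that meet it is small. Let $X^{(k)}$ be the union of $P$ and the handles of index at most $k$.

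\smallskip
\noindent{\em Step 1: Replacing the 2--handles.}
Write each 2--handle as $D^2\times[-1,1]^2$. Reparametrizing the cocore, we may assume that the attaching spheres of the 3--handles meet it in disks $D^2\times\{1\}\times\{y_j\}$ with $|y_j|<\epsilon$. Let $F\subset D^2\times(-1,1)$ be obtained from $D^2\times\{0\}$ by adding trivial tubes, whose number will be chosen below. A bicollar of $F$ in $D^2\times(-1,1)$, multiplied by $[-\epsilon,\epsilon]$, is a copy of $F\times D^2$ attached along the same framed circle as the 2--handle. Let $A\subset X^{(2)}$ be the union of $X^{(1)}$ with these thickened surfaces.

In each 2--handle, let $M\subset D^2\times[-1,1]$ be the region between the bicollar of $F$ and $D^2\times\{1\}$. Extend the core of each 3--handle $e$ by the appropriate copies $M\times\{y_j\}$. We obtain disjoint, compact, connected, orientable 3--manifolds $N^0_e$, properly embedded in $X-\Int A$. They are small, hence two-sided, and their boundaries $\Sigma_e\subset\partial A$ are connected. If we cut $X-\Int A$ along all of them, each resulting piece is compact and small. Indeed, what remains of a 2--handle consists of the slabs $M\times[y_j,y_{j+1}]$ and one further connected piece. Each of these meets the belt region in the product of $D^2$ with a single arc, so it is joined to just one 4--handle.

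We now choose the genera of the surfaces $F$. Give $\widetilde X^{(1)}$ a Weinstein structure, using the hypothesized structures on the components of $\widetilde P$, and trivialize its determinant line bundle. Make the attaching circles of the 2--handles of $\widetilde X$ Legendrian by a small isotopy. Let $r$ be any integer cochain on these 2--handles with the parities specified in Lemma~\ref{surface}(b). Each 2--handle of $X$ has only two lifts, so we can choose its genus large enough to apply that lemma to both. Then $\widetilde A$ is built from $\widetilde P$ and balls by a locally finite collection of Weinstein handles, and $c_1(\widetilde A)$ is the restriction of $[r]\in{\rm H}^2(\widetilde X^{(2)})$. Inclusion is an isomorphism ${\rm H}_2(\widetilde A,\widetilde X^{(1)};\Z_2)\to{\rm H}_2(\widetilde X^{(2)},\widetilde X^{(1)};\Z_2)$, so it is surjective on absolute ${\rm H}_2$ with $\Z_2$ coefficients. It follows that $[r]$ reduces to $w_2(\widetilde X^{(2)})$.

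Every oriented 4--manifold, compact or not, is spin$^c$ \cite{TV}. Let $c\in{\rm H}^2(\widetilde X)$ lift $w_2$. Then $c|\widetilde X^{(2)}-[r]=2y$ for some class $y$. Both $c$ and $[r]$ vanish in ${\rm H}^2(\widetilde X^{(1)})={\rm H}^2(\widetilde P)$, the former because each component of $P$ lies in a contractible set. This group is torsion-free, so $y$ also vanishes there, and is represented by a cochain on the 2--handles. Add twice this cochain to $r$, and choose the genera using the new $r$. We have now arranged that $c_1(\widetilde A)=c|\widetilde A$.

\smallskip
\noindent{\em Step 2: Replacing the 3--handles.}
Let $\xi$ be the contact structure on $\partial\widetilde A$. Each $\Sigma_e$ has two lifts to $\partial\widetilde A$. Both bound in $\widetilde X$, so $c$, and hence $e(\xi)$, vanishes on them. Make all of these lifts convex by small isotopies, with a locally finite family of disjoint invariant neighborhoods. Applying Lemma~\ref{exist} to the two lifts of $\Sigma_e$ gives a single 3--manifold $N_e$ spanning contact forms for both. Let
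$$Y=A\cup\bigcup_e N_e\times[-1,1],$$
where the pieces are attached along bicollars of the surfaces $\Sigma_e$ in $\partial A$. Since $N_e$ and $N^0_e$ are connected with the same boundary, Step~1 shows that every component of $\partial Y$ is compact.

Fix a contact form for $\xi$ that equals the spanned form on each of the regions $\Sigma_e\times[-t_0,t_0]$ required by Lemma~\ref{glue}. Any compact subset of $\widetilde Y$ lies in the union of a finite subhandlebody of $\widetilde A$ and finitely many of the attached pieces. (We count the components of $\widetilde P$ as 0--handles here.) The subhandlebody is a Liouville domain. Taking it large enough and adding a piece of its symplectization, we may assume that its contact form is a constant multiple of the fixed one on any given compact subset of $\partial\widetilde A$. Lemma~\ref{glue} now gives a contact structure on $\partial\widetilde Y$ with the following property.
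\begin{itemize}
\item[$(*)$] Every compact subset of $\widetilde Y$ lies in a convex domain $W\subset\widetilde Y$. Any given finite set of components of $\partial\widetilde Y$ can be assumed to be components of $\partial W$, with their contact structures.
\end{itemize}
We do not require the symplectic forms on different domains $W$ to agree.

\smallskip
\noindent{\em Step 3: Recovering $X$.}
The manifold $N_e$ is obtained from $N^0_e$, relative to its boundary, by surgery on a framed link $L_e$ (see \cite{R}). Surger $X$ along the circles $L_e\times\{0\}$ in a bicollar $N^0_e\times[-1,1]$, with the induced framings. This replaces the bicollar by two copies of the trace of the 3--dimensional surgery, glued along $N_e$. After doing so for all $e$, we have a manifold containing $Y$. The closure of the complement of $Y$ is a locally finite disjoint union of compact, connected manifolds $C$. Each is made by adding 2--handles to one of the small pieces found in Step~1.

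Give each $C$ a handle decomposition with one 0--handle and no 4--handles. Surger a circle running once over each 1--handle, thereby trading that handle for a 2--handle. By general position, these circles can be taken to lie in the original small piece of $X$. Now remove the 0--handle and turn the decomposition upside down. What remains of $C$ is built on $\partial C$ with finitely many 1-- and 2--handles. Let $V$ be the union of $Y$ with all of these handles. We have shown that $\Int V$ is obtained from $X$ by surgering a locally finite link $\Lambda\subset X-P$ with small components, and deleting a closed, discrete set $\Delta$ disjoint from $P$.

By smallness, $\Lambda$ bounds a locally finite family of generically immersed disks in $X-P$. Remove each double point by pushing one sheet along an arc in the other and off of its boundary. Each disk contains only finitely many such arcs, so we obtain a locally finite family of disjoint embedded disks. Thus, the surgeries and $\Delta$ are contained in a locally finite family of disjoint smooth balls in $X-P$, whose complement in $X$ is an open subset of $\Int V$.

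Connect these balls to infinity by a locally finite family of disjoint, properly embedded rays that otherwise avoid the balls and $P$. To find the rays, exhaust $X$ by compact sets whose complementary components all have noncompact closure. For each ball, choose a ray avoiding the largest of these sets that the ball misses. The other balls and the components of $P$ have connected boundaries, so the rays can be rerouted around them, and general position makes the rays disjoint. Deleting a closed regular neighborhood of each ball together with its ray does not change the diffeomorphism type of $X$. We obtain a smooth embedding
$$j\co X\to\Int V$$
that is the identity on $\Int P$.

\smallskip
\noindent{\em Step 4: Casson handles.}
Let $Y_1$ be the union of $Y$ and the 1--handles of $V$. Attach their lifts to $\widetilde Y$ as Weinstein handles. The boundary components of $\widetilde Y_1$ are still compact, and $(*)$ holds for $\widetilde Y_1$. Apply Lemma~\ref{casson} in each boundary component to the attaching link of the 2--handles of $\widetilde V$. Let $V^+$ be the interior of the manifold obtained by attaching the resulting Casson handles to $\widetilde Y_1$. A compact subset of $V^+$ meets only finitely many stages of finitely many Casson handles. By $(*)$ and Lemma~\ref{casson}, it has a neighborhood that embeds in a convex domain.

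Each 2--handle of $V$ has now been assigned two Casson handles, one from each lift. Replace it by a common refinement of these, and let $V'$ be the interior of the result. Then $\widetilde V'$ embeds smoothly in $V^+$, preserving orientation. By Freedman's theorem, there is a homeomorphism $\Int V\to V'$ that is the identity on $\Int Y_1$. Pull back the smoothing of $V'$ by this homeomorphism and then by $j$. The resulting smoothing of $X$ is tight, and agrees with the original on $\Int P$. The two smoothings of $\Int V$ are stably isotopic because ${\rm H}^3(\Int V,\Int Y_1;\Z_2)=0$, so the same holds for their pullbacks to $X$.
\end{proof}

\section{Uncountable families}\label{Uncountable}

We now construct the submanifolds $P$ to which Theorem~\ref{tight} will be applied. Each contains a torus, on which one surgery kills the Seiberg--Witten invariants of suitable ambient manifolds. Linearity will then force the other surgeries to multiply those invariants by prescribed integers.

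Let $K$ be the untwisted, positive Whitehead double of the right-handed trefoil. It has a Legendrian representative with $\tb=1$ \cite{Ru}, and it is topologically slice since its Alexander polynomial is 1 \cite{FQ}. Let $Q$ be obtained from $B^4$ by attaching 2--handles along $K$ with framing 0 and along a meridian of $K$ with framing $-2$. Then $Q$ is a Weinstein domain with $b^+(Q)=1$. It contains the 0--trace of $K$, whose homology generator pairs to $\pm1$ with the class of the other handle.

Let $H$ be obtained from $B^4$ by attaching 0--framed 2--handles along the split union of $K_1=K$ and its mirror image $K_2$. Denote their cores by $D_1$ and $D_2$. The link is topologically slice, so $H$ embeds in $\R^4$ with bicollared boundary. Its smoothing extends over the connected, noncompact complement by \cite{Q}. Thus, as in \cite{infR4}, $H$ lies smoothly in a manifold $R$ homeomorphic to $\R^4$.

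Take an unknotted torus in a smooth ball in $R-H$. Isotope it in the complement of the 0--handle of $H$ by $m$ finger moves through each $D_i$, where $m$ will be large. The resulting torus $T$ meets each $D_i$ in $m$ positive and $m$ negative points, and is still unknotted in some smooth ball $B\subset R$. Let $P$ be a regular neighborhood of the union of the 0--handle, $D_1$, $D_2$ and $T$. Note that $P$ contains a copy of $H$.

Let $\nu T$ be a tubular neighborhood of $T$ in the interior of $P\cap B$. The meridian $\mu\subset\partial\nu T$ generates $\pi_1(B-T)\cong\Z$. Let $\ell\subset\partial\nu T$ be a push-off of an essential simple closed curve on $T$, chosen to be nullhomotopic in $B-T$. For any subset $U\supset\nu T$ of $R$ and any $k\ge0$, let $U(k)$ be the result of regluing $\nu T$ so that $\mu+k\ell$ bounds a disk. In particular, $U(0)=U$. The manifold $B(k)$ is simply connected, with Euler characteristic 1 and boundary $S^3$, so it is homeomorphic to $B$ relative to the boundary \cite{F}. Hence $U(k)$ is homeomorphic to $U$ whenever $U\supset B$.

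\begin{lem}\label{P}
The group ${\rm H}_1(P(1))$ is torsion-free. If $m$ is sufficiently large, then $P(1)$ with either orientation is a Weinstein domain with $c_1=0$.
\end{lem}

\begin{proof}
Let $D_i^\circ=D_i-\Int\nu T$, a sphere with $2m+1$ holes. Then $P(1)$ is made from the disjoint union of $B^4$ and $T^2\times D^2$ by attaching each $D_i^\circ\times D^2$ along $K_i$ and $2m$ parallel copies of $\mu$, half with each orientation. The framing is 0 on $K_i$, and is given by a constant vector field in $T^3$ on the copies of $\mu$. In the decomposition of Lemma~\ref{surface}(a), the two attaching circles are nullhomologous. This proves the first assertion.

In $P(1)$, the curve bounding a disk in $T^2\times D^2$ is $\mu+\ell$, and the pair $\mu,\mu+\ell$ extends to a basis of ${\rm H}_1(T^3)$. We can therefore identify $T^2\times D^2$ with the unit disk cotangent bundle of $T^2$, linearly on the boundary, so that $\mu$ is the $x$--direction for the contact form $\cos z\,dx+\sin z\,dy$. By reflecting $y$, we can do this for either orientation of $P(1)$. The copies of $\mu$ can be isotoped through disjoint parallel circles into the torus $z=\pi/2$. They are then Legendrian. Their contact framing is the constant vector field $\partial_z$, so $\tw=0$, and their rotation numbers cancel in pairs.

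Choose any Legendrian representatives of the knots $K_i$ (which are mirrored if the orientation is reversed). In Lemma~\ref{surface}(a) we have $s=\tb(K_i)+2m-1$. This is congruent to $\rot(K_i)$ mod~2, and is at least $|\rot(K_i)|$ for large $m$. Thus, both 2--handles can be made Weinstein with rotation number 0. Since the determinant line bundle is trivial on $B^4$ and on the cotangent bundle, $c_1=0$.
\end{proof}

Fix such an $m$. Fix also an open subset $U\subset R$ that is homeomorphic to $\R^4$, has compact closure, and contains $P\cup B$. In the next lemma, $U$ may carry {\em any} smoothing that agrees with that of $R$ near $P$. Such a smoothing of one $U(k)$ determines one on all of them.

\begin{lem}\label{multiply}
Let $k\ge1$, and let $Z(k)$ be a smooth, closed, connected, oriented 4--manifold with $b^+>1$. Suppose it contains disjoint smoothly embedded copies of $Q$, preserving orientation, and of $U(k)$, with either orientation. Let $Z(j)$ be obtained by replacing $U(k)$ with $U(j)$. Then $\delta(Z(k))=k\,\delta(Z(1))$.
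\end{lem}

\begin{proof}
The manifolds $Z(j)$ are all homeomorphic. Whichever way it is oriented, the copy of $H$ in $U(0)\subset Z(0)$ contains the 0--trace of the mirror of $K$. Join this by a thickened arc to the 0--trace of $K$ in $Q$, and slide one 2--handle over the other. For a suitable choice of sign, the new attaching circle is the connected sum of $K$ with its reversed mirror, with framing 0. This knot is smoothly slice, so $Z(0)$ contains a smooth sphere of square 0, representing the sum or difference of the generators of the two traces. One generator vanishes in $Z(0)$ since $U(0)$ is contractible. The other has infinite order, since it pairs nontrivially with a class in $Q$. By Theorem~\ref{sw}(b), all invariants of $Z(0)$ vanish.

Let $E$ be the common exterior of the tori. The core torus in each $Z(j)$ is nullhomologous, since $U(j)$ is contractible. Hence $b^+(E)=b^+(Z(j))$. Moreover, every spin$^c$ structure on $Z(j)$ has Chern class vanishing on $\partial E$, and is determined by its restriction to $E$, because the kernel of ${\rm H}^2(Z(j))\to{\rm H}^2(E)$ is generated by the dual of that torus. So each sum $\SW(\mu+j\ell,\mathfrak s)$ has at most one term, and their greatest common divisor as $\mathfrak s$ varies is $\delta(Z(j))$. Since $\mu+k\ell=(1-k)\mu+k(\mu+\ell)$, Theorem~\ref{sw}(c) gives
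$$\SW(\mu+k\ell,\mathfrak s)=k\,\SW(\mu+\ell,\mathfrak s)$$
for every $\mathfrak s$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and \ref{order}]
Start with a smoothing of $X$ in the given stable isotopy class. Choose a locally finite family of disjoint, closed tubular neighborhoods $E_n\cong\R^3\times[0,\infty)$ of properly embedded rays, for $n\in\Z^+$. Form the end-sum with a copy of $R(1)$ along each ray, using a ray in $R(1)$ disjoint from the closure of $U(1)$. This changes the smoothing only inside the sets $E_n$, and preserves its stable isotopy class (see \cite[Section~7]{MinGen}). Each $\Int E_n$ now contains a copy $P_n(1)\subset U_n(1)$ of $P(1)\subset U(1)$, together with its compact closure. By Lemma~\ref{P}, Theorem~\ref{tight} applies to $\bigcup P_n(1)$. Let $X_1$ be the resulting tight smoothing. From now on, $U_n(1)$ carries the smoothing inherited from $X_1$. This is unchanged near $P_n(1)$, so Lemma~\ref{multiply} applies to each $U_n$.

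Let $p_n$ be the $n^{\rm th}$ prime, and obtain $X^*$ from $X_1$ by replacing every $U_n(1)$ with $U_n(p_n)$. These changes occur inside a locally finite family of disjoint topological balls, so $X^*$ is again a smoothing of $X$ in the given stable class. For $S\subset\Z^+$, define the open subset
$$X_S=X^*-\bigcup_{n\notin S}E_n.$$
With respect to the smoothing that we started with, this subset is diffeomorphic to $X$. Such a diffeomorphism exhibits $X_S$ as a smoothing of $X$, which lies in the given stable class by naturality of the difference class. Part (a) of Theorem~\ref{order} is immediate.

For (b), let $n\in S-S'$, and suppose a neighborhood of the compact set $\cl U_n(p_n)\subset X_S$ embeds smoothly in $X_{S'}$. Since $U_n(p_n)$ is simply connected, its image lifts to a diffeomorphic copy $U'\subset\widetilde X_{S'}$ with compact closure. This closure meets only finitely many lifts of the sets $\cl U_i(p_i)$, and each of those has $i\in S'$. Take the union of $\cl U'$ with these lifts, and undo the surgery in each lift, restoring $U_i(1)$. The result is a compact subset of $\widetilde X_1$. By tightness, it has a neighborhood embedded in a convex domain $W$.

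Apply Theorem~\ref{facts}(c) to the disjoint union of $W$ and two copies of $Q$. We obtain a closed symplectic manifold $Z_1$ with $b^+(Z_1)>1$, so $\delta(Z_1)=1$. Now perform the finitely many surgeries again, inside $Z_1$, and call the result $Z$. By Lemma~\ref{multiply}, applied once for each surgery, $\delta(Z)$ is a (possibly empty) product of primes $p_i$ with $i\in S'$. However, $Z$ contains $U'\cong U_n(p_n)$ disjointly from $Q$, so the same lemma shows that $p_n$ divides $\delta(Z)$. This contradicts $n\notin S'$, and proves Theorem~\ref{order}. In particular, distinct subsets $S$ give nondiffeomorphic smoothings, which proves Theorem~\ref{main}.
\end{proof}

\end{document}
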